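% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=1150
\def\ep{\varepsilon}
\def\tr{\operatorname{tr}}

\topmatter
\title The critical exponent \\ for the symplectic Calabi-Yau equation \endtitle
\abstract
We show that $L^2$ solutions of the Calabi-Yau equation on an almost complex four-manifold are smooth. The exponent is sharp, and below it the topology changes: solutions in weak $L^2$ exist on closed manifolds with no symplectic structure, in fact on every simply connected four-manifold after stabilization. In real dimension $2n$ we prove that $n(n-1)$ is the exact integrability which forces the class of a solution to contain a taming symplectic form.
\endabstract
\endtopmatter

\document

\head Introduction \endhead

This note extends the optimal local regularity theory of the complex Monge-Amp\`ere equation on surfaces to non-integrable structures. Throughout, $J$ is a smooth almost complex structure. A real 2-form $\omega$ is {\it positive\/} if almost everywhere it is $J$-invariant and $\omega(v,Jv)>0$ for $v\ne0$. Closedness is understood in the sense of distributions.

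\proclaim{Theorem 1} Let $J$ and a smooth positive volume form $\sigma$ be given on a domain $\Omega\subset\Bbb R^4$. If $\omega\in L^2(\Omega)$ is positive and
$$d\omega=0,\qquad \omega^2=\sigma,\tag 1$$
then $\omega$ is smooth. On $\Omega'\Subset\Omega$ it is bounded in terms of $\Omega'$, $\Omega$, $J$, $\sigma$ and the rate at which $\int_{\{|\omega|>K\}}|\omega|^2$ tends to $0$ as $K\to\infty$.
\endproclaim

For integrable $J$ the form has a local potential, and (1) is the complex Monge-Amp\`ere equation with $n=2$. B\l ocki and Dinew [3] proved that its plurisubharmonic $W^{2,p}$ solutions are smooth when $p>n(n-1)$. Wang, Wang and Zhou [14] recently reached $p=n(n-1)$. For general $J$ there is no scalar potential, and (1) is a first order system.

This system was introduced by Donaldson [5]. He conjectured that on a closed manifold its smooth solutions in the class of a taming symplectic form obey uniform estimates. Weinkove [15] and Tosatti, Weinkove and Yau [12] obtained such estimates under additional hypotheses, and by [12] it suffices to bound $\omega$ in $L^\infty$. An $L^1$ bound is automatic. Theorem 1 shows that the conjecture is equivalent to uniform integrability of $|\omega|^2$. We do not prove the conjecture itself.

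B\l ocki's example [2] shows that $L^2$ cannot be replaced by any $L^p$ with $p<2$. In the almost complex setting much more than regularity is lost.

\proclaim{Theorem 2} Let $X_1,\dots,X_k$, $k\ge2$, be closed connected symplectic four-manifolds, and let
$$M=X_1\#\cdots\#X_k\#(k-1)(S^2\times S^2).$$
Then $M$ carries a smooth $J$, a smooth positive volume form $\sigma$ and a positive solution $\omega$ of (1) which lies in weak $L^2$ and is smooth outside $k-1$ disjoint $J$-holomorphic tori.
\endproclaim

The Seiberg-Witten invariants of these connected sums vanish. By Taubes' theorem [11], no symplectic form induces their orientation. For example, $\#3(S^2\times S^2)$ has no symplectic form at all. Thus an $L^2$ solution makes a manifold symplectic, while for weak $L^2$ solutions on simply connected manifolds no obstruction survives stabilization except the existence of $J$:

\proclaim{Corollary} Let $X$ be a closed simply connected oriented smooth four-manifold. For all large $m$ with $b^+(X)+m$ odd, the manifold $X\#m(S^2\times S^2)$ carries a solution as in Theorem 2.
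\endproclaim

The existence of a symplectic form does not require a smooth density, and in this form the result holds in every dimension, with the exponent of [3].

\proclaim{Theorem 3} Let $(M,J)$ be closed of real dimension $2n\ge4$. Let $\omega\in L^{n(n-1)}(M)$ be closed and positive, with $\omega^n$ bounded below by a smooth positive volume form. Then the class $[\omega]$ contains a symplectic form taming $J$. For every $n$ this fails if $\omega$ is only assumed to lie in $L^p$ for all $p<n(n-1)$.
\endproclaim

The main step for Theorem 1 is inequality (8) below, which plays the role of the twice differentiated equation. As in [1] and [3] we replace the Laplacian by averages, but we average the form itself over a family of diffeomorphisms. The passage from (8) to higher integrability follows the scheme of [14], with additional error terms caused by $J$. It uses the Fefferman-Phong inequality in the form due to Chiarenza and Frasca [4]: if $V\ge0$ and $\int_{B(x,\ep)}V^2\le\Lambda\ep^2$ for all balls in $\Bbb R^4$, then for compactly supported $f\in W^{1,2}$
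$$\int V^{3/2}|f|^{3/2}\le C\Lambda^{3/4}\int|\nabla f|^{3/2}.\tag 2$$

\head Proof of Theorem 1 \endhead

We write $d^cf=-df\circ J$. The letters $c,C$ denote positive constants under control. After a linear change of coordinates and a dilation, we may assume that $\bar B_3\subset\Omega$ and that there is a smooth frame $e_1$, $e_2=Je_1$, $e_3$, $e_4=Je_3$ close to the standard one. Let $\omega_0$ be the positive form for which this frame is orthonormal, and put
$$u=\tr\omega=\omega(e_1,e_2)+\omega(e_3,e_4).$$
Then $u$ is comparable to $|\omega|$, and $u\ge c$ by (1).

We will need a regularized version of Chirka's function (see [6]). Fix $x_0$, take a $J(x_0)$-invariant Euclidean norm, and set
$$s=(|x-x_0|^2+\ep^2)^{1/2},\qquad \psi=\log s+As.$$
For the constant structure $J(x_0)$, the Levi forms of $\log s$ and $s$ are bounded below by $c\ep^2/s^4$ and $c/s$. Passing to $J$ changes them by $O(1/s)$ and $O(1)$, respectively. So there are $A_0$ and $s_0$ such that, in any dimension,
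$$dd^c\psi(v,Jv)\ge c\,(\ep^2s^{-4}+As^{-1})|v|^2\qquad\text{if }A\ge A_0,\ s\le s_0.\tag 3$$

\subhead Averaging \endsubhead
Let $k(y)=c_0(1-|y|^2)_+^2$ and $k_1(y)=\frac{c_0}6(1-|y|^2)_+^3$ on $\Bbb R^4$, with $\int k_1=2$. Then
$$\nabla k_1=-yk,\qquad k_1\le Ck,\qquad k^2\le Ck_1.$$
Put $E(x)y=\sum y_ae_a(x)$ and $\Psi_y(x)=x+E(x)y$. For small $h>0$ define
$$\gamma_h=h^{-2}\int k(y)\big(\Psi_{hy}^*\omega-\omega\big)\,dy.$$
We also introduce
$$\align
u_h(x)&=\int_{|y|<1}u(\Psi_{hy}x)\,dy+h^{-2}\int_0^h\tau\int_{|y|<1}u(\Psi_{\tau y}x)\,dy\,d\tau,\\
D_h(x)&=h^{-2}\int k(y)\big(\log u(\Psi_{hy}x)-\log u(x)\big)_+^2\,dy.
\endalign$$
As $h\to0$, the function $u_h$ tends to a constant multiple of $u$ in $L^2_{loc}$.

We first claim that
$$\omega\wedge\gamma_h\ge(cD_h-Cuu_h)\,\sigma.\tag 4$$
Fix $x$ and $y$, and write $\omega'=(\Psi_{hy}^*\omega)(x)$, $u'=u(\Psi_{hy}x)$ and $(\Psi_{hy}^*\sigma)(x)=\kappa^2\sigma$. The form $\omega'$ is positive for a complex structure within $Ch$ of $J(x)$. Hence $\omega'=\omega''+\beta$, where $\omega''$ is $J(x)$-invariant, $\beta$ is anti-invariant, $|\beta|\le Chu'$ and $\tr\omega''=u'(1+O(h))$.

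Since $(\omega'')^2=\kappa^2\sigma-\beta^2$, for a large constant $C_1$ the form $H=\omega''+C_1h^2u'\omega_0$ has $H^2\ge\kappa^2\sigma$ and positive trace. It is therefore positive. Its eigenvalues $\mu_1\ge\mu_2$ with respect to $\omega$ satisfy $\mu_1\mu_2\ge\kappa^2$ and $\mu_1\ge\tr H/u$. As $\kappa=1+O(h)$,
$$\frac{\omega\wedge H}\sigma=\frac{\mu_1+\mu_2}2\ge\kappa\cosh\log\frac{\mu_1}\kappa\ge\kappa+c\Big(\log\frac{u'}u\Big)_+^2-Ch^2.$$
Moreover $\omega\wedge\beta=0$, so $\omega\wedge\omega'\ge\omega\wedge H-Ch^2uu'\sigma$. Finally, $\kappa$ is smooth in $hy$ and $k$ is even, whence $\int k(\kappa-1)\,dy=O(h^2)$. Integration in $y$ gives (4).

Next we find a primitive of $\gamma_h$. The homotopy formula gives $\gamma_h=da_h$, where
$$a_h(v)=h^{-2}\int_0^h\!\!\int k(y)\,\omega_{\Psi_{\tau y}x}\big(E(x)y,\,d\Psi_{\tau y}v\big)\,dy\,d\tau.$$
Put
$$W_\tau(x,z)=\int k_1(y)\,\omega(z+\tau E(x)y)\,dy,\qquad
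G_h(x)=h^{-2}\int_0^h\tau\,\tr W_\tau(x,x)\,d\tau,$$
with the trace taken in the frame at $x$. Then $G_h>0$ and $G_h\to u$ in $L^2_{loc}$. We claim that
$$a_h=d^cG_h+b_h,\qquad |b_h|\le Cu_h,\qquad |b_h|^2\le CG_hu_h.\tag 5$$

For a closed 2-form $W$, a constant structure $J$ and a constant frame as above, summing $dW(Jv,e_a,Je_a)=0$ over $a$ gives
$$\sum_a\partial_{e_a}W(Je_a,Jv)=d^c(\tr W)(v).\tag 6$$
In the definition of $a_h$, replace the two arguments of $\omega$ by $J(x)E(x)y$ and $J(x)v$. This changes the value of $\omega$ by $O(\tau u(\Psi_{\tau y}x))$. Now use $yk=-\nabla k_1$ and apply (6) to $W_\tau(x,\cdot)$, which is closed in $z$. The inner integral becomes $\tau\,d^c_z\tr W_\tau(x,z)(v)$ at $z=x$.

To replace $d_z$ by the total differential, we must also differentiate the frame and the kernel in $x$. The resulting kernels are bounded by $C(k_1+|y||\nabla k_1|)\le Ck$. Altogether,
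$$|b_h|\le Ch^{-2}\int_0^h\tau\int k(y)\,u(\Psi_{\tau y}x)\,dy\,d\tau.$$
This gives the first bound in (5). The second follows from $k^2\le Ck_1$ and the Schwarz inequality.

For fixed $h$, both $a_h$ and $\nabla G_h$ are dominated by a Riesz potential of order one of $u\in L^2$. Hence they belong to $L^4_{loc}$.

\subhead The basic inequality \endsubhead
Let $\Phi\in C^2[0,\infty)$ satisfy $\Phi(0)=0$ and $\Phi',\Phi''\ge0$, with $\Phi'(t)$ and $t\Phi''(t)$ bounded. Let $0\le\eta\in C_0^\infty(B_3)$. Multiply (4) by $\eta\Phi'(G_h)$ and integrate by parts. This is legitimate: the multiplier is bounded and in $W^{1,4}$, $a_h\in L^4$, $da_h\in L^2$, and $\omega$ is an $L^2$ limit of smooth closed forms.

We use the symmetry of $df\wedge d^c\eta\wedge\omega$ in $f$ and $\eta$, and the inequality
$$|dG_h\wedge b_h\wedge\omega|\le dG_h\wedge d^cG_h\wedge\omega+Cu|b_h|^2\sigma.$$
With (5) we obtain
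$$\aligned c\int\eta\,\Phi'(G_h)D_h\le{}&\int\Phi(G_h)\,dd^c\eta\wedge\omega\\
&+C\int\big[(\eta+|\nabla\eta|)\Phi'(G_h)+\eta\,G_h\Phi''(G_h)\big]uu_h.\endaligned\tag 7$$

For $\Phi(t)=t$ this bounds $D_h$ in $L^1_{loc}$. Interchanging the two points removes the positive part, so locally
$$\iint_{|x-x'|\le h/4}|\log u(x)-\log u(x')|^2\,dx\,dx'\le Ch^6.$$
Thus $\log u\in W^{1,2}_{loc}$. It follows that $D_h$ converges in $L^1_{loc}$ to a function comparable to $|\nabla\log u|^2$. Letting $h\to0$ in (7), along a sequence for which $G_h\to u$ almost everywhere, we arrive at
$$\aligned c\int\eta\,\Phi'(u)|\nabla\log u|^2\le{}&\int\Phi(u)\,dd^c\eta\wedge\omega\\
&+C\int\big[(\eta+|\nabla\eta|)\Phi'(u)+\eta\,u\Phi''(u)\big]u^2.\endaligned\tag 8$$

\subhead Growth on small balls \endsubhead
Let $x_0\in B_2$ and $\ep\le\delta/2$, where $\delta$ is small enough for (3) to hold on $B(x_0,\delta)$ and $A\delta\le1$. Take a standard cut-off function $\chi$ supported in $B(x_0,\delta)$ and equal to $1$ on $B(x_0,\delta/2)$. We use (8) with
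$$\eta=\chi\,(\psi^*-\psi),\qquad \psi^*=\max_{\bar B(x_0,\delta)}\psi.$$
Where $\nabla\chi\ne0$ we have $s\approx\delta$ and $\psi^*-\psi\le C$. Everywhere $\eta+\chi|\nabla\psi|\le C\chi/s$, with $C$ independent of $A$. Writing $\Theta=\Phi'(u)+u\Phi''(u)$ and using $\Phi(u)\le u\Phi'(u)$, we get from (3) and (8)
$$c\int\chi\,\Phi(u)\,u\,\Big(\frac{\ep^2}{s^4}+\frac As\Big)\le\frac C{\delta^2}\int_{B(x_0,\delta)}\Theta u^2+C\int\chi\,\frac{\Theta u^2}s.\tag 9$$

First take $\Phi(t)=t$, and fix $A$ so large that the last term is absorbed on the left. This determines an upper bound $\delta_0\le1/2$ for $\delta$, and gives
$$\int_{B(x_0,\ep)}u^2\le C\ep^2,\qquad x_0\in B_2,\ \ep\le1.\tag 10$$

Now let $1\le r<R\le2$ with $\delta=R-r\le\delta_0$, and put
$$\nu=\nu(K,R)=\int_{B_R\cap\{u>K\}}u^2.$$
Choose $\Phi$ with $\Phi=0$ on $[0,K]$, $\Phi'=1$ on $[2K,\infty)$ and $t\Phi''\le C$. For $x_0\in B_r$, split the last integral in (9) at distance $\lambda\le1$ from $x_0$. By (10) it is at most $C(\lambda+\nu/\lambda)$, and hence at most $C\nu^{1/2}$. Since $\Phi(u)\ge u/3$ for $u\ge3K$, the function $V=u\,\bold 1_{B_r\cap\{u>3K\}}$ satisfies
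$$\int_{B(x,\ep)}V^2\le C\delta^{-2}\nu^{1/2}\ep^2\tag 11$$
on every ball. Indeed, balls meeting $B_r$ can be recentered in $B_r$, and for $\ep\ge c\delta$ the bound is trivial.

The same $\Phi$ and an ordinary cut-off function in (8) give
$$\int_{B_{r+\delta/2}\cap\{u>2K\}}|\nabla\log u|^2\le C\delta^{-2}\nu.\tag 12$$

\subhead Boundedness \endsubhead
Let $\zeta$ be a cut-off function between $B_r$ and $B_{r+\delta/2}$, and set
$$f=\zeta\big(\min(u,L)^{1/3}-(3K)^{1/3}\big)_+.$$
By Young's inequality and (12),
$$\int|\nabla f|^{3/2}\le C\int_{B_{r+\delta/2}\cap\{u>3K\}}u^{1/2}\big(|\nabla\log u|^{3/2}+\delta^{-3/2}\big)\le C\delta^{-2}\nu.$$
On $B_r\cap\{6K<u\le L\}$ we have $V^{3/2}f^{3/2}\ge cu^2$. Applying (2) and (11) and letting $L\to\infty$, we obtain
$$\nu(6K,r)\le C(R-r)^{-7/2}\,\nu(K,R)^{11/8}.\tag 13$$

Put $\nu_j=\nu(6^jK_0,\,3/2+2^{-j}\delta_0)$. By (13) there are constants $C_2,C_3$ such that $y_j=C_2C_3^j\nu_j$ satisfies $y_{j+1}\le y_j^{11/8}$. Choose $K_0$ so that $y_0\le1/2$. This is where the rate in the statement enters. Then $\nu_j$ decays doubly exponentially, and $u\in L^q(B_{3/2})$ for every finite $q$.

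We finish by Moser iteration. For $m\ge2$ take $\Phi'(t)=t^m/(1+(t/L)^m)$ in (8), so that $t\Phi''\le m\Phi'$, and let $L\to\infty$. With the Sobolev inequality in $\Bbb R^4$ this gives, for $1\le r<R\le3/2$,
$$\Big(\int_{B_r}u^{2m}\Big)^{1/2}\le\frac{Cm^3}{(R-r)^2}\int_{B_R}u^{m+2}.$$
Iterate with $m+2=p_j=2^{j+2}+4$, for which $2m=p_{j+1}$. Since $\sum j/p_j$ and $\prod p_j/(p_j-2)$ converge, $u$ is bounded on $B_1$, with the asserted dependence.

\subhead Smoothness \endsubhead
Now $\omega$ is bounded and uniformly positive. Let $\beta_1,\beta_2$ be a smooth frame of the anti-invariant forms, so that $\omega\wedge\beta_i=0$. For a unit vector $e$ put $\tilde\omega=\omega(\cdot+he)$ and $\xi=\tilde\omega-\omega$. Then
$$\xi\wedge\beta_i=O(h),\qquad \xi\wedge(\omega+\tilde\omega)=O(h).\tag 14$$
The wedge product has signature $(3,3)$, and for small $h$ it is uniformly positive on the span of $\beta_1,\beta_2,\omega+\tilde\omega$. Hence $\xi^2/\sigma\le-c|\xi|^2+Ch^2$.

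For any constant 2-form $\alpha$ we have $\xi=d\int_0^h\iota_e(\omega-\alpha)(\cdot+\tau e)\,d\tau$. Integrating $\xi^2$ against the square of a cut-off function, we conclude that $\omega\in W^{1,2}_{loc}$ and
$$\ep^2\int_{B(x,\ep/2)}|\nabla\omega|^2\le C\int_{B(x,\ep)}\big(|\omega-\alpha|^2+\ep^2\big).\tag 15$$

Let $U(x,\ep)$ be $\ep$ plus the mean square oscillation of $\omega$ on $B(x,\ep)$. For fixed $x$, by (15), the forms $\omega(x+\ep\,\cdot)$ subconverge in $L^2_{loc}$ as $\ep\to0$. The limit is a bounded closed positive form on $(\Bbb R^4,J(x))$ with constant square. Its potential is in $W^{2,p}_{loc}$ for all finite $p$, and so is smooth by [3]. An entire solution of the complex Monge-Amp\`ere equation with constant right-hand side and bounded complex Hessian has constant complex Hessian [9]. Thus $U(x,\ep)\to0$.

We claim that, for a suitable $\theta<1/4$, we have $U(x,\theta\ep)\le\frac12U(x,\ep)$ whenever $U(x,\ep)$ is small enough. Suppose this fails along a sequence with $U_j=U(x_j,\ep_j)\to0$. Let $\alpha_j$ be the corresponding means of $\omega$; we may assume $x_j\to x$ and $\alpha_j\to\alpha$. By (15), the forms
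$$v_j=U_j^{-1/2}\big(\omega(x_j+\ep_j\,\cdot)-\alpha_j\big)$$
are bounded in $W^{1,2}(B_{1/2})$, and so subconverge in $L^2$ to some $v$.

Differentiating $\omega\wedge\beta_i=0$ and $\omega^2=\sigma$, we see that each derivative of $v$ is closed and wedge-orthogonal to $\beta_1(x),\beta_2(x),\alpha$. It is therefore anti-self-dual and harmonic for a constant metric under control. So the mean square oscillation of $v$ on $B_\theta$ is at most $C\theta^2$. This is a contradiction if $C\theta^2+\theta<1/2$.

By Campanato's criterion, $\omega$ is locally H\"older continuous. Write $\xi/h=da$ with $d^*a=0$. Then (14) is a determined first order elliptic system for $a$, whose coefficients and right-hand side are H\"older continuous uniformly in $h$. The Schauder estimates give $\omega\in C^{1,\gamma}_{loc}$ for some $\gamma>0$, and differentiating repeatedly gives $\omega\in C^\infty$. \qed

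\head Proof of Theorem 2 \endhead

We start with an explicit analogue of B\l ocki's example. On $T^2\times\Bbb R^2$, with coordinates $(s,t,x,y)$, write $w=x+iy=re^{i\theta}$ and define a smooth $J$ by
$$J(\partial_s+x\partial_x-y\partial_y)=\partial_t,\qquad J\partial_x=\partial_y.$$
The torus $\{w=0\}$ is $J$-holomorphic. For functions $P,Q,F$ of $(x,y)$, the form
$$\omega=dP\wedge ds+dQ\wedge dt+F\,dx\wedge dy\tag 16$$
is closed, and $\omega^2=2\,dQ\wedge dP\wedge ds\wedge dt$ does not involve $F$. Evaluating $\omega$ on the frame above, we see that it is $J$-invariant exactly when
$$P_x=Q_y+yF,\qquad P_y=xF-Q_x.\tag 17$$
Take
$$Q=\frac{x^2-y^2}r,\qquad P=\frac{2xy}r,\qquad F=\frac3r,$$
so that $Q+iP=re^{2i\theta}$. Both sides of the first equation in (17) equal $2y^3/r^3$, and both sides of the second equal $2x^3/r^3$. Furthermore,
$$\omega^2=4\,ds\wedge dt\wedge dx\wedge dy.$$
Since $F>0$, the form is positive. It is closed across the torus, being the differential of the $W^{1,1}$ form $P\,ds+Q\,dt+3r\,d\theta$. Finally $|\omega|\approx1/r$, so $\omega$ lies in weak $L^2$.

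We insert this model into a double cover of $\Bbb C^2$ branched along the Clifford torus. Put
$$Q_0=\tfrac12(|z_1|^2-1),\qquad P_0=\tfrac12(|z_2|^2-1),\qquad t=\arg z_1,\qquad s=\arg z_2.$$
The standard symplectic form is then $dP_0\wedge ds+dQ_0\wedge dt$. The set
$$N=\{(z,w)\in\Bbb C^2\times\Bbb C:\ w^2=Q_0+iP_0\}$$
is a smooth four-manifold, and $(s,t,w)$ are coordinates on $N\cap\{|w|<1/2\}$.

On $\{|w|\ge1/4\}$ let $\omega$ be the pullback of the standard form. On $\{|w|<1/2\}$ define it by (16) with $Q+iP=h(r)e^{2i\theta}$. Here $h'>0$, $h=r$ near $0$, and $h=r^2$ for $r\ge1/4$. We take $F=3/r$ near $0$ and $F=0$ for $r\ge1/4$. The two definitions agree, and on $\{|w|<1/2\}$
$$\omega^2=\frac{4hh'}r\,ds\wedge dt\wedge dx\wedge dy.$$
Thus $\omega$ is symplectic off the torus, and $\omega^2$ is a smooth volume form on $N$.

Where $|z|^2>2$ we have $Q_0+P_0>0$, so $Q_0+iP_0$ has two global square roots there. Hence $N$ has two ends, each symplectomorphic to $\{|z|^2>2\}$. Adding a point at each end gives a closed manifold with an action of $T^2$. Its orbit space is a square whose sides have isotropy groups $(1,0)$, $(0,1)$, $(1,0)$, $(0,1)$. By [7] this manifold is $S^2\times S^2$.

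Scale the symplectic forms of the $X_i$ so that each contains two disjoint Darboux balls of radius $3$. Join $X_i$ to $X_{i+1}$ by removing a ball of radius $2$ from each and gluing in $N\cap\{|z|<3\}$ along the two shells $\{2<|z|<3\}$. This produces $M$ and $\omega$. Compatible complex structures on a symplectic vector space form a contractible set, so the model $J$ extends from a neighborhood of the tori to a smooth structure on $M$ for which $\omega$ is positive. With $\sigma=\omega^2$, this proves Theorem 2. \qed

\demo{Proof of the Corollary} Choose simply connected $X_i$ so that $M$ has the signature and the parity of $X$. In the odd case use copies of $\Bbb{CP}^2$ and $\Bbb{CP}^2\#2\overline{\Bbb{CP}}{}^2$. In the even case the signature is divisible by $16$. We then use K3 surfaces and copies of a simply connected spin projective surface of positive signature, which exists by [8].

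By Wall's theorem [13] and the classification of indefinite forms, for large $m$ the manifold $X\#m(S^2\times S^2)$ is diffeomorphic to $M\#m'(S^2\times S^2)$ for some $m'\ge0$. Since $b^+(M)$ is odd, $m'$ is even precisely when $b^+(X)+m$ is odd. Each additional $X_i=S^2\times S^2$ in Theorem 2 adds two copies of $S^2\times S^2$. \qed
\enddemo

\head Proof of Theorem 3 \endhead

Fix a Hermitian metric and put $u=|\omega|$. The smallest eigenvalue of $\omega$ is at least $cu^{1-n}$.

We use Sullivan's duality [10]. If $[\omega]$ contains no taming form, the Hahn-Banach theorem gives a closed current
$$T(\alpha)=\int\alpha(v,Jv)\,d\tilde\mu$$
with $T([\omega])\le0$, where $\tilde\mu$ is a probability measure on the unit tangent bundle. Let $\mu$ be its projection to $M$. For a fixed cut-off function $\chi$ near $x_0$ we have $T(dd^c(\chi\psi))=0$. Together with (3) this gives
$$\mu(B(x_0,\ep))\le C\ep^2.\tag 18$$

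Choose vector fields $V_1,\dots,V_l$ spanning $TM$, and let $\Psi_y$ now denote the time-one flow of $\sum y_aV_a$. With a smooth compactly supported probability density $\rho$ on $\Bbb R^l$, set
$$\omega_\ep=\int\rho(y)\,\Psi_{\ep y}^*\omega\,dy,\qquad (f)_\ep=\int\rho(y)\,f\circ\Psi_{\ep y}\,dy.$$
For small $\ep$ the maps $y\mapsto\Psi_{\ep y}(x)$ are submersions. So $\omega_\ep$ is smooth and belongs to $[\omega]$, and for $f\ge0$
$$(f)_\ep(x)\le C\ep^{-2n}\int_{B(x,C\ep)}f.$$
By (18), the function $\ep^{-2n}\mu(B(\cdot,C\ep))$ has $L^1$ norm at most $C$ and $L^\infty$ norm at most $C\ep^{2-2n}$. Apply H\"older's inequality, after splitting $f$ into a bounded part and a part of small norm. For $0\le f\in L^p$ with $1<p<\infty$, we find
$$\int(f)_\ep\,d\mu=o\big(\ep^{-(2n-2)/p}\big).\tag 19$$

Let $v$ be a unit vector and $v'=d\Psi_{\ep y}v$. Then $d\Psi_{\ep y}Jv=Jv'+e$ with $|e|\le C\ep$. By the Schwarz inequality for the metric of $\omega$,
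$$\omega(v',Jv'+e)\ge\tfrac12\omega(v',Jv')-\tfrac12\omega(e,Je)\ge cu^{1-n}-C\ep^2u.$$
It is essential that the error is quadratic in $\ep$. Put $I_1=\int(u)_\ep\,d\mu$ and $I_2=\int(u^{n-1})_\ep\,d\mu$. By Jensen's inequality,
$$T([\omega])=T(\omega_\ep)\ge\frac c{I_2}-C\ep^2I_1.$$
Since $u\in L^{n(n-1)}$ and $u^{n-1}\in L^n$, (19) gives $I_1=o(\ep^{-2/n})$ and $I_2=o(\ep^{-2+2/n})$. Thus $\ep^2I_1I_2\to0$, and $T([\omega])>0$. This contradiction proves the first assertion.

For the second we compactify a variant of the example in [2]. Let $M$ be the projective closure of the total space of $\Cal O(-1)^{\oplus(n-1)}$ over $\Bbb{CP}^1$, and let $S$ be the zero section. Contracting $S$ maps $M$ onto the projective cone in $\Bbb{CP}^{2n-2}$ over the Segre variety $\Bbb{CP}^1\times\Bbb{CP}^{n-2}$. In affine coordinates $Z$ centered at the vertex,
$$|Z|^2=|z'|^2(1+|z_n|^2),$$
where $z'\in\Bbb C^{n-1}$ is the fiber coordinate.

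Take $f$ with $f''>0$, such that $f(\tau)=e^{(1-1/n)\tau}$ near $-\infty$ and $f'(\tau)=e^\tau/(1+e^\tau)$ near $+\infty$. Then $\omega=dd^cf(\log|Z|^2)$ is K\"ahler on $M\setminus S$. Near $S$ it has the potential
$$|z'|^{2-2/n}(1+|z_n|^2)^{1-1/n}.$$
The Monge-Amp\`ere density of this function is homogeneous of degree $0$ and unitarily invariant in $z'$. It therefore depends only on $z_n$, and is smooth and positive.

We have $|\omega|\approx|z'|^{-2/n}$, so $\omega\in L^p$ for all $p<n(n-1)$. Since $\omega$ is exact near $S$, its class vanishes on this holomorphic curve and contains no taming form. \qed

\Refs

\ref\no 1\by E. Bedford, B. A. Taylor\paper The Dirichlet problem for a complex Monge-Amp\`ere equation\jour Invent. Math.\vol 37\yr 1976\endref

\ref\no 2\by Z. B\l ocki\paper On the regularity of the complex Monge-Amp\`ere operator\jour Contemp. Math.\vol 222\yr 1999\endref

\ref\no 3\by Z. B\l ocki, S. Dinew\paper A local regularity of the complex Monge-Amp\`ere equation\jour Math. Ann.\vol 351\yr 2011\endref

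\ref\no 4\by F. Chiarenza, M. Frasca\paper A remark on a paper by C. Fefferman\jour Proc. Amer. Math. Soc.\vol 108\yr 1990\endref

\ref\no 5\by S. K. Donaldson\paper Two-forms on four-manifolds and elliptic equations\inbook Inspired by S. S. Chern\publ World Scientific\yr 2006\endref

\ref\no 6\by S. Ivashkovich, J.-P. Rosay\paper Schwarz-type lemmas for solutions of $\bar\partial$-inequalities and complete hyperbolicity of almost complex manifolds\jour Ann. Inst. Fourier\vol 54\yr 2004\endref

\ref\no 7\by P. Orlik, F. Raymond\paper Actions of the torus on 4-manifolds I\jour Trans. Amer. Math. Soc.\vol 152\yr 1970\endref

\ref\no 8\by U. Persson, C. Peters, G. Xiao\paper Geography of spin surfaces\jour Topology\vol 35\yr 1996\endref

\ref\no 9\by D. Riebesehl, F. Schulz\paper A priori estimates and a Liouville theorem for complex Monge-Amp\`ere equations\jour Math. Z.\vol 186\yr 1984\endref

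\ref\no 10\by D. Sullivan\paper Cycles for the dynamical study of foliated manifolds and complex manifolds\jour Invent. Math.\vol 36\yr 1976\endref

\ref\no 11\by C. H. Taubes\paper The Seiberg-Witten invariants and symplectic forms\jour Math. Res. Lett.\vol 1\yr 1994\endref

\ref\no 12\by V. Tosatti, B. Weinkove, S.-T. Yau\paper Taming symplectic forms and the Calabi-Yau equation\jour Proc. London Math. Soc.\vol 97\yr 2008\endref

\ref\no 13\by C. T. C. Wall\paper On simply-connected 4-manifolds\jour J. London Math. Soc.\vol 39\yr 1964\endref

\ref\no 14\by J. Wang, W. Wang, B. Zhou\paper Interior regularity of $W^{2,p}$ solutions to the complex Monge-Amp\`ere equation\paperinfo arXiv:2612.33541\endref

\ref\no 15\by B. Weinkove\paper The Calabi-Yau equation on almost-K\"ahler four-manifolds\jour J. Differential Geom.\vol 76\yr 2007\endref

\endRefs

\enddocument
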